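\documentclass[11pt]{article}
\usepackage{amsfonts,latexsym,amsmath,amssymb,amsthm}

\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lem}[theorem]{Lemma}
\newtheorem{thm}[theorem]{Theorem}
\newtheorem{cor}[theorem]{Corollary}
\newtheorem{defi}[theorem]{Definition}
\newtheorem{rem}[theorem]{Remark}

\def\dist{{\rm dist\,}}
\def\diam{{\rm diam\,}}
\def\R{\mathbb{R}}
\def\Z{\mathbb{Z}}
\def\C{\mathbb{C}}
\def\W{\mathcal{W}}
\def\E{\mathcal{E}}

\title{\bf A Grunsky inequality for conformal immersions\\
of closed surfaces into $\R^n$}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{document}
\maketitle

\begin{abstract}
{\noindent
Let $f:\Sigma \to \R^n$ be a branched conformal immersion of a closed
Riemann surface. A measure $\nu$ on $\Sigma$ with total mass zero has a
Green energy $I_\Sigma(\nu)$, which depends only on the conformal
structure, and its image in $\R^n$ has a logarithmic energy $I_f(\nu)$.
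We prove that
$$
(8\pi-\W(f))\,I_\Sigma(\nu) \leq 4\pi\, I_f(\nu) \leq \W(f)\,I_\Sigma(\nu),
$$
where $\W$ is the Willmore energy. Both inequalities are attained in
every genus. We deduce a Teichm\"uller ring theorem, a H\"older estimate
and a lower eigenvalue bound for surfaces below $8\pi$. We also obtain
$\W(f) \geq 8\pi - 12\pi^2 (\log 2) \int_\Sigma |\theta|^2$ for every closed,
nonexact one-form $\theta$ with integer periods. All constants are
explicit and independent of the genus and the codimension.}
\end{abstract}

\section{Introduction}
Let $\Sigma$ be a closed, connected Riemann surface of genus $p$, and let
$f:\Sigma \to \R^n$ be a conformal immersion with induced metric $g$ and
mean curvature vector $H = \Delta_g f$. Its Willmore energy is
$$
\W(f) = \frac{1}{4}\int_\Sigma |H|^2\,d\mu_g.
$$
One always has $\W(f) \geq 4\pi$, and Li and Yau showed that $f$ is
an embedding if $\W(f) < 8\pi$ \cite{LY}. Our subject is the relation
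which an energy bound imposes between the conformal structure of $\Sigma$
and the Euclidean distances in $f(\Sigma)$.

Write $\beta^n_p$ for the infimum of $\W$ in genus $p$, and $\omega^n_p$
for the least value of $4\pi + \sum_i (\beta^n_{p_i}-4\pi)$ over
the nontrivial partitions $p = \sum_i p_i$. Kuwert and Li \cite{K-L}
proved that immersions of fixed genus with
$\W(f) \leq \Lambda < \min(8\pi,\omega^n_p)$ stay in a compact part of
moduli space, and that they subconverge to an embedding after M\"obius
transformations. This extended work of Kuwert and Sch\"atzle \cite{K-S}
in codimension one and two; see also Rivi\`ere \cite{R}. The proof in
\cite{K-L} goes through the bound for $\int |A|^2$ given by the
Gau{\ss}-Bonnet formula, and then through a compactness argument.
It therefore depends on the genus and gives no constants.
The limit $\beta^n_p \to 8\pi$ as $p \to \infty$ was also obtained by
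compactness \cite{K-L-S}. The value $\beta^n_1 = 2\pi^2$ is now known,
by Marques and Neves \cite{M-N} for $n=3$ and by a preprint of Ni
and Wang \cite{N-W} for all $n$. A preprint of L.~and S.~Heller \cite{H-H}
determines $\beta^3_p$ for large $p$.\\
\\
We show that the intrinsic and the extrinsic geometry are tied by a single
inequality, in which neither $p$ nor $n$ appears. If $G$ is a Green
function of $\Sigma$, then for measures $\nu$ of total mass zero and
finite energy
\begin{equation}\label{intro}
\Big| \iint \Big(\frac{1}{2\pi}\log \frac{1}{|f(x)-f(y)|} - G(x,y)\Big)
\,d\nu\,d\nu \Big|
\leq \Big(\frac{\W(f)}{4\pi}-1\Big) \iint G(x,y)\,d\nu\,d\nu.
\end{equation}
This has the form of Grunsky's inequality for univalent functions
\cite{G}, in K\"uhnau's version for functions with a quasiconformal
extension \cite{Ku}. The number $\W(f)/4\pi-1$ takes the place of the
dilatation, and it reaches one at the Li-Yau threshold.

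The proof has two ingredients. The remainder in Simon's monotonicity
formula \cite{S} is a nonnegative kernel on $\Sigma \times \Sigma$, whose
integral in the first variable is constant. We observe that this kernel
is symmetric with respect to the Green energy. An argument of Krein
\cite{Kr} and Lax \cite{Lax} then turns its bound in total variation
into a bound in energy. The same symmetrization is classical for the
Neumann-Poincar\'e operator, see \cite{K-P-S}. Earlier results in a
related direction are the one-sided comparison of heat kernels on minimal
submanifolds in \cite{C-L-Y}, and the Poincar\'e inequalities for
varifolds under density bounds in \cite{Me}.

The question raised at the end of \cite{K-L}, whether $\omega^n_p > 8\pi$
for all $n$ and $p$, is not answered here. Neither do we prove
$\beta^n_p \geq 2\pi^2$ for all $p \geq 2$. Our results give this lower
bound only for the conformal classes described in Section 5.

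Section 2 collects the tools. Inequality \eqref{intro} is
Theorem \ref{main}, and it is followed by the corresponding trace and
extension estimates. In Section 4 we derive the ring theorem and an
explicit modulus of continuity. Section 5 contains Theorem \ref{period},
a quantitative form of the bound $8\pi$ in \cite{K-L} which is uniform
in the genus.

\section{Conformal immersions and logarithmic potentials}

We use branched conformal immersions in the sense of Section 3 in
\cite{K-L}. All we need from there is that such a map is nonconstant
and belongs to $W^{2,2}(\Sigma,\R^n)$, and that its induced metric is
continuous, conformal, and positive away from finitely many points.
In particular it is Lipschitz. Throughout we put
$$
d = \frac{\W(f)}{4\pi},
$$
and we write $\int_\Sigma |D\varphi|^2$ for the conformally invariant
Dirichlet integral.

\subsection{Green energy and logarithmic energy}

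Fix a smooth conformal metric on $\Sigma$. Its Green function $G$ is
symmetric, and differs from $-\frac{1}{2\pi}\log \dist(x,y)$ by a bounded
function. Let $\E$ be the space of finite signed Borel measures $\nu$
on $\Sigma$ with
$$
\nu(\Sigma) = 0 \quad \mbox{ and } \quad
\iint |\log \dist(x,y)|\,d|\nu|(x)\,d|\nu|(y) < \infty.
$$
By classical potential theory, see \cite{La}, the integral
$I_\Sigma(\nu,\nu') = \iint G\,d\nu\,d\nu'$ converges absolutely and is a
scalar product on $\E$. The Green energy $I_\Sigma(\nu) = I_\Sigma(\nu,\nu)$
satisfies
\begin{equation}\label{dual}
I_\Sigma(\nu)^{\frac{1}{2}} = \sup \Big\{ \int_\Sigma \varphi\,d\nu:
\varphi \in C^\infty(\Sigma),\, \int_\Sigma |D\varphi|^2 \leq 1 \Big\}.
\end{equation}
Thus it depends only on the conformal structure, and it is continuous
under uniform convergence of Riemannian metrics.

A compactly supported signed measure $\sigma$ on $\R^N$ has finite
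energy if $\log|y-y'|$ is integrable for $|\sigma| \otimes |\sigma|$.
For two such measures with total mass zero we put
$$
I(\sigma,\sigma') = \int U_\sigma\,d\sigma', \quad \mbox{ where }
U_\sigma(y) = \frac{1}{2\pi} \int \log \frac{1}{|y-y'|}\,d\sigma(y').
$$
In any dimension $N$, the form $I$ is well-defined, symmetric and
positive semidefinite. This follows from the positive definiteness of the
Gaussian kernels and the formula
$$
\log \frac{1}{r} = \frac{1}{2}\int_0^\infty \big(e^{-tr^2}-e^{-t}\big)\,\frac{dt}{t}.
$$
In particular the Cauchy-Schwarz inequality holds for $I$. We write
$I(\sigma) = I(\sigma,\sigma)$.

\begin{defi}
Let $f:\Sigma \to \R^n$ be Lipschitz. A finite signed measure $\nu$ on
$\Sigma$ is admissible for $f$, if $\nu(\Sigma) = 0$ and
$\log |f(x)-f(y)|$ is integrable for $|\nu| \otimes |\nu|$. We then put
$$
I_f(\nu) = I(f_\ast \nu) =
\frac{1}{2\pi} \iint \log \frac{1}{|f(x)-f(y)|}\,d\nu(x)\,d\nu(y).
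$$
\end{defi}

Admissible measures belong to $\E$, and the converse holds if $f$ is a
smooth embedding. A M\"obius transformation changes $\log|y-y'|$ by a term
$\alpha(y)+\alpha(y')$. Hence $I_f$ is M\"obius invariant, as long
as the image remains bounded.

\subsection{The kernel in the monotonicity formula}

The next lemma is the monotonicity identity from \cite{S}, written as a
differential equation.

\begin{lem}\label{kernel}
For a smooth embedding $f:\Sigma \to \R^n$ and $x \neq y$ let
$$
P(x,y) = \frac{1}{16\pi}
\Big| H(x) + 4\,\frac{(f(x)-f(y))^\perp}{|f(x)-f(y)|^2} \Big|^2,
$$
where $\perp$ is the projection onto the normal space at $x$. Then $P$ is
bounded, and for each $y \in \Sigma$ we have in the sense of distributions
\begin{equation}\label{laplace}
\frac{1}{2\pi}\, \Delta_g \log |f-f(y)| =
\delta_y + \Big(P(\cdot,y) - \frac{|H|^2}{16\pi}\Big)\mu_g.
\end{equation}
In particular
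\begin{equation}\label{mass}
\int_\Sigma P(x,y)\,d\mu_g(x) = d-1 \quad \mbox{ for all } y \in \Sigma.
\end{equation}
\end{lem}

\begin{proof}
Put $X = f-f(y)$ and $r = |X|$. As $f$ is a smooth embedding of a compact
surface, we have $|X^\perp| \leq Cr^2$, so that $P$ is bounded.
Away from $y$ we calculate
$$
\Delta_g \log r = \frac{2+\langle H,X \rangle}{r^2} - \frac{2|X^\top|^2}{r^4}
= \frac{\langle H,X^\perp \rangle}{r^2} + \frac{2|X^\perp|^2}{r^4}
= \frac{1}{8}\Big|H + \frac{4X^\perp}{r^2}\Big|^2 - \frac{1}{8}|H|^2.
$$
The flux of $\log r$ through small circles about $y$ tends to $2\pi$, which
gives \eqref{laplace}. Testing with a constant gives \eqref{mass}.
\end{proof}

\subsection{Approximation by smooth embeddings}

Since our estimates do not depend on $n$, we may add dimensions to remove
branch points and double points. Fix a smooth conformal embedding
$f_0:\Sigma \to \R^{N}$ with induced metric $g_0$. For instance, compose a
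holomorphic embedding into a complex projective space with an isometric
embedding of that space. The mollification below is the one from
\cite{S-U}, compare Section 2 of \cite{K-L}.

\begin{lem}\label{approx}
Let $f:\Sigma \to \R^n$ be a branched conformal immersion. There are
smooth maps $f_\tau$, converging uniformly to $f$ as $\tau \searrow 0$,
such that the embeddings $f_{\varepsilon,\tau} = (f_\tau,\varepsilon f_0)$
have the following properties.
\begin{itemize}
\item[{\rm (a)}] For fixed $\varepsilon > 0$, their induced metrics converge
uniformly to the conformal metric $g + \varepsilon^2 g_0$.
\item[{\rm (b)}] $\lim_{\varepsilon \searrow 0} \lim_{\tau \searrow 0}
\W(f_{\varepsilon,\tau}) = \W(f)$.
\end{itemize}
\end{lem}

\begin{proof}
Define $f_\tau$ by mollifying $f$ at scale $\tau$ in finitely many charts,
and gluing with a partition of unity. Then $f_\tau \to f$ uniformly and in
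$W^{2,2}$, and $Df_\tau$ is bounded. In a chart, $Df_\tau(x)$ is up to an
error $O(\tau)$ an average of $Df$ over a disk $B = B_{C\tau}(x)$, with a
weight bounded by $C\tau^{-2}$. If $L$ is the mean of $Df$ on $B$, then by
the Poincar\'e inequality
$$
\frac{1}{|B|}\int_B |Df-L|^2 \leq C \int_B |D^2 f|^2 \to 0
\quad \mbox{ uniformly in } x.
$$
Hence $Df_\tau(x)-L \to 0$, and $L^TL$ differs from the mean of
$g = Df^T Df$ on $B$ by a term going to zero, both uniformly in $x$.
As $g$ is continuous, this proves (a).

In the formula $H = g^{ij}(\partial^2_{ij} f)^\perp$, applied to
$f_{\varepsilon,\tau}$ with $\varepsilon$ fixed, the coefficients are bounded
and converge in measure, while the second derivatives converge in $L^2$.
Therefore $\W(f_{\varepsilon,\tau})$ converges to the energy of
$(f,\varepsilon f_0)$. In a conformal chart with
$g_{ij} = e^{2u}\delta_{ij}$ and $(g_0)_{ij} = e^{2u_0}\delta_{ij}$,
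the Willmore integrand of this map is
$$
\frac{|\Delta f|^2 + \varepsilon^2|\Delta f_0|^2}{4(e^{2u} + \varepsilon^2 e^{2u_0})}
\leq \frac{|\Delta f|^2}{4e^{2u}} + \frac{|\Delta f_0|^2}{4e^{2u_0}}.
$$
Claim (b) follows by dominated convergence.
\end{proof}

\section{Comparison of the two energies}

\begin{thm}\label{main}
Let $f:\Sigma \to \R^n$ be a branched conformal immersion of a closed,
connected Riemann surface. Then every admissible measure $\nu$ satisfies
\begin{equation}\label{grunsky}
\Big(2-\frac{\W(f)}{4\pi}\Big)\, I_\Sigma(\nu) \leq I_f(\nu)
\leq \frac{\W(f)}{4\pi}\, I_\Sigma(\nu).
\end{equation}
\end{thm}

\begin{proof}
We first assume that $f$ is a smooth embedding. Put $k = d-1$, and define
$$
T\nu = \Big(\int_\Sigma P(\cdot,y)\,d\nu(y)\Big)\,\mu_g
$$
for any finite signed measure $\nu$. By Lemma \ref{kernel} the measure
$T\nu$ has bounded density. Since $P \geq 0$, equation \eqref{mass} gives
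\begin{equation}\label{variation}
(T\nu)(\Sigma) = k\,\nu(\Sigma) \quad \mbox{ and } \quad
|T\nu|(\Sigma) \leq k\,|\nu|(\Sigma).
\end{equation}
In particular $T$ maps $\E$ into itself.

Let $G$ be the Green function of the induced metric, normalized to have
mean value zero. Solving \eqref{laplace}, we get for all $x \neq y$
$$
\frac{1}{2\pi}\log \frac{1}{|f(x)-f(y)|} =
G(x,y) + \int_\Sigma G(x,z)P(z,y)\,d\mu_g(z) - v(x) + c(y).
$$
Here $v$ is the Green potential of $|H|^2/16\pi$, and $c(y)$ is the mean
value of the left hand side with respect to $x$. Both functions are bounded.
For $\nu,\nu' \in \E$ we integrate against $d\nu(y)\,d\nu'(x)$. The last two
terms drop out, and we arrive at
\begin{equation}\label{identity}
I(f_\ast \nu,f_\ast \nu') = I_\Sigma(\nu,\nu') + I_\Sigma(T\nu,\nu').
\end{equation}
The first two expressions in \eqref{identity} are symmetric in $\nu$ and
$\nu'$. Consequently
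$$
I_\Sigma(T\nu,\nu') = I_\Sigma(\nu,T\nu') \quad
\mbox{ for all } \nu,\nu' \in \E.
$$

Now we argue as in \cite{Kr,Lax}. Fix $\nu \in \E$ and let
$a_j = I_\Sigma(T^j \nu)$ for $j \geq 0$. We claim that
\begin{equation}\label{contraction}
a_1 \leq k^2 a_0.
\end{equation}
We may assume $a_1 > 0$. By symmetry and Cauchy-Schwarz we have
$$
a_j = I_\Sigma(T^{j-1}\nu,T^{j+1}\nu) \leq \sqrt{a_{j-1}\,a_{j+1}}
\quad \mbox{ for } j \geq 1.
$$
Thus all $a_j$ are positive and the quotients $a_{j+1}/a_j$ are
nondecreasing, so that
$$
a_j \geq a_0 \Big(\frac{a_1}{a_0}\Big)^j.
$$
On the other hand $T\nu$ has bounded density, hence its Green potential
$\psi$ is bounded. Using the symmetry again and then \eqref{variation},
we estimate
$$
a_j = I_\Sigma(T\nu,T^{2j-1}\nu) = \int_\Sigma \psi\,d(T^{2j-1}\nu)
\leq k^{2j-1}\, \|\psi\|_{L^\infty}\, |\nu|(\Sigma).
$$
Taking $j$-th roots and letting $j \to \infty$ proves \eqref{contraction}.
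By \eqref{identity} we conclude
$$
|I_f(\nu) - I_\Sigma(\nu)| = |I_\Sigma(T\nu,\nu)| \leq \sqrt{a_0a_1}
\leq k\,I_\Sigma(\nu),
$$
which is \eqref{grunsky}.

In the general case we apply this to the embeddings $f_{\varepsilon,\tau}$
from Lemma \ref{approx}, each with its induced conformal structure.
For fixed $\varepsilon$, the Green energies converge to $I_\Sigma(\nu)$ as
$\tau \searrow 0$, by \eqref{dual} and Lemma \ref{approx}(a). The
logarithmic energies converge to that of $f_\varepsilon = (f,\varepsilon f_0)$,
because
$$
\big|\log |f_{\varepsilon,\tau}(x)-f_{\varepsilon,\tau}(y)|\big|
\leq C(\varepsilon) + |\log \dist(x,y)|.
$$
For $\varepsilon \leq 1$ we have moreover
$$
\big|\log |f_\varepsilon(x)-f_\varepsilon(y)|\big|
\leq C + \big|\log |f(x)-f(y)|\big|.
$$
Since $\nu$ is admissible, $I_{f_\varepsilon}(\nu) \to I_f(\nu)$ by dominated
convergence. The theorem now follows from Lemma \ref{approx}(b).
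\end{proof}

Both inequalities in \eqref{grunsky} are attained. Let
$f:\Sigma \to S^2 \subset \R^3$ be holomorphic of degree $m$, so that
$\W(f) = 4\pi m$. On the round sphere the two energies agree, by the
theorem itself. If $\nu = f^\ast \nu_0$ for a smooth two-form $\nu_0$
with integral zero, then
$$
I_\Sigma(\nu) = m\,I_{S^2}(\nu_0) \quad \mbox{ and } \quad
I_f(\nu) = m^2 I_{S^2}(\nu_0).
$$
This gives equality on the right. If $m = 2$ and $\nu$ is odd under the
covering involution, then $f_\ast \nu = 0$, and we have equality on the
left. Such double covers exist in every genus. We do not claim that the
factors are optimal for noninteger values of $d$.\\
\\
The dual form of the upper bound is a trace inequality, valid at every
energy level.

\begin{cor}\label{trace}
Let $f:\Sigma \to \R^n$ be a smooth conformal immersion, and let $\sigma$ be a
measure with density in $C^\infty_0(\R^n)$ and total mass zero. Then
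$$
\int_\Sigma |D(U_\sigma \circ f)|^2 \leq \frac{\W(f)}{4\pi}\, I(\sigma).
$$
In particular, for $n = 4$ and $U \in C^\infty_0(\R^4)$ we have
$$
\int_\Sigma |D(U \circ f)|^2 \leq \frac{\W(f)}{16\pi^2} \int_{\R^4} |\Delta U|^2.
$$
\end{cor}

\begin{proof}
For $\nu = -\Delta_g(U_\sigma \circ f)\,\mu_g$, Theorem \ref{main} yields
$$
I_\Sigma(\nu) = \int_\Sigma |D(U_\sigma \circ f)|^2 = I(\sigma,f_\ast \nu)
\leq \big(I(\sigma)\, d\, I_\Sigma(\nu)\big)^{\frac{1}{2}}.
$$
For $n = 4$, the fundamental solution of $\Delta^2$ is
$-\frac{1}{8\pi^2}\log|y|$. Thus if $\sigma$ has density
$\frac{1}{4\pi}\Delta^2 U$, then $U_\sigma = U$ and
$I(\sigma) = \frac{1}{4\pi}\int |\Delta U|^2$.
\end{proof}

The lower bound allows us to extend functions from the surface to the
ambient space.

\begin{cor}\label{extension}
Let $f:\Sigma \to \R^n$ be a smooth conformal embedding with $\W(f) < 8\pi$.
For any $\varphi \in C^\infty(\Sigma)$ there are a constant $c$ and a measure
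$\nu \in \E$ with bounded density, such that
$$
\varphi = c + U_{f_\ast \nu} \circ f \quad \mbox{ and } \quad
I_f(\nu) \leq \frac{4\pi}{8\pi-\W(f)} \int_\Sigma |D\varphi|^2.
$$
\end{cor}

\begin{proof}
Put $\nu_0 = -(\Delta_g \varphi)\,\mu_g$. Since $k < 1$ in \eqref{variation},
the series $\nu = \sum_{j \geq 0} (-T)^j \nu_0$ converges in total variation.
The measure $\nu = \nu_0 - T\nu$ has bounded density and total mass zero.
By \eqref{laplace} we have
$$
-\Delta_g (U_{f_\ast \nu} \circ f) = \nu + T\nu = \nu_0,
$$
which gives the representation of $\varphi$. Using \eqref{dual} and
Theorem \ref{main}, we get
$$
I_f(\nu)^2 = \Big(\int_\Sigma \varphi\,d\nu\Big)^2
\leq I_\Sigma(\nu) \int_\Sigma |D\varphi|^2
\leq \frac{I_f(\nu)}{2-d} \int_\Sigma |D\varphi|^2,
$$
and the estimate follows.
\end{proof}

\section{Distortion of conformal immersions}

Let $E,F \subset \Sigma$ be disjoint, compact and connected, each containing
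more than one point. Their extremal distance $M(E,F)$ is given by
$$
\frac{1}{M(E,F)} = \inf \Big\{ \int_\Sigma |D\varphi|^2:
\varphi \in C^\infty(\Sigma),\, \varphi = 0 \mbox{ on } E,\,
\varphi = 1 \mbox{ on } F \Big\}.
$$

\begin{thm}\label{ring}
Let $f:\Sigma \to \R^n$ be a branched conformal immersion. Denote by $r$ and
$R$ the minimum and maximum of $|f(x)-f(y)|$ for $x \in E$, $y \in F$.
Then with $M = M(E,F)$ we have
$$
r^2\, e^{-\frac{1}{2}\W(f) M} \leq \diam f(E)\,\diam f(F)
\leq 16\,R^2\, e^{-\frac{1}{2}(8\pi-\W(f)) M}.
$$
\end{thm}

\begin{proof}
All quantities in the statement converge under the approximation of
Lemma \ref{approx}, so we may assume that $f$ is a smooth embedding.
Write $a = \diam f(E)$ and $b = \diam f(F)$.

As $a,b \leq 2R$, the upper bound is trivial for $d \geq 2$. Let $d < 2$.
The connected set $f(E)$ projects orthogonally onto an interval of length $a$,
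whose logarithmic capacity is $a/4$. We lift the equilibrium measure of the
interval to a probability measure $\nu_E$ on $E$, using a Borel section.
The projection does not increase distances, hence
$$
\iint \log \frac{1}{|f(x)-f(y)|}\,d\nu_E\,d\nu_E \leq \log \frac{4}{a}.
$$
Define $\nu_F$ in the same way. Then $\nu = \nu_F-\nu_E$ is admissible, and
$I_\Sigma(\nu) \geq M$ by \eqref{dual}. Theorem \ref{main} implies
$$
(2-d)M \leq I_f(\nu) \leq \frac{1}{2\pi} \log \frac{16R^2}{ab}.
$$

For the lower bound, take disjoint compact neighborhoods $E',F'$ of $E,F$
with smooth boundary, and let $a',b',r'$ be the corresponding numbers. Let
$\varphi$ be the continuous function which is $0$ on $E'$, $1$ on $F'$ and
harmonic elsewhere. Its Dirichlet integral $J$ satisfies $J \geq 1/M$.
We have $-\Delta_g \varphi = J \nu$, where $\nu = \nu_{F'}-\nu_{E'}$ for
probability measures on $\partial F'$ and $\partial E'$ with bounded density
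with respect to arclength. Then $I_\Sigma(\nu) = 1/J \leq M$, and
Theorem \ref{main} gives
$$
\frac{1}{2\pi} \log \frac{(r')^2}{a'b'} \leq I_f(\nu) \leq d\,M.
$$
We conclude by shrinking the neighborhoods.
\end{proof}

For the round sphere, the upper bound is a form of Teichm\"uller's ring
theorem, and the constant $16$ cannot be lowered, see Chapter 4 of \cite{A}.

Now fix a smooth conformal metric on $\Sigma$ with area measure $\mu_0$ of
total mass one. By the Hersch lemma, see \cite{LY}, an immersion can be mapped
by a M\"obius transformation into $S^n \subset \R^{n+1}$, in such a way that
its mean value for $\mu_0$ vanishes. In this normalization we obtain an
explicit modulus of continuity below $8\pi$. In particular no bubbles can form.

\begin{cor}\label{hoelder}
Let $f:\Sigma \to S^n \subset \R^{n+1}$ be a conformal immersion with
$\int_\Sigma f\,d\mu_0 = 0$. Let $\phi:\overline{D} \to \Sigma$ be a conformal
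embedding of the closed unit disk, such that $\mu_0(\phi(D)) \leq \frac{1}{3}$.
Then
$$
\diam (f \circ \phi)(D_\varrho) \leq 64\, \varrho^{\,2-\frac{\W(f)}{4\pi}}
\quad \mbox{ for } 0 < \varrho < 1.
$$
\end{cor}

\begin{proof}
Take $E = \phi(\overline{D}_\varrho)$ and $F = \Sigma \backslash \phi(D)$, so that
$M(E,F) = \frac{1}{2\pi}\log \frac{1}{\varrho}$ and $R \leq 2$. By
Theorem \ref{ring} it suffices to show $\diam f(F) \geq 1$. Otherwise
$\langle f,e \rangle > \frac{1}{2}$ on $F$ for any $e \in f(F)$. But then
$\int_\Sigma \langle f,e \rangle\,d\mu_0 > \frac{1}{2}\cdot\frac{2}{3} - \frac{1}{3} = 0$,
a contradiction.
\end{proof}

The first eigenvalue of the induced metric satisfies
$\lambda_1\, \mu_g(\Sigma) \leq 2\W(f)$ by \cite{LY}. Below $8\pi$ there is an
estimate in the opposite direction.

\begin{cor}\label{eigenvalue}
Any smooth immersion $f:\Sigma \to \R^n$ satisfies
$$
\lambda_1\, \mu_g(\Sigma) \geq \frac{8\pi - \W(f)}{7}.
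$$
\end{cor}

\begin{proof}
We may assume $W = \W(f) < 8\pi$. Put $A = \mu_g(\Sigma)$ and
$L = \diam f(\Sigma)$. By \cite{LY}, the area of $f$ in the spherical metric
$4r^2 (r^2+|y-y_0|^2)^{-2}|dy|^2$ is at most $W$. This implies
$\mu_g(f^{-1}(B_r(y_0))) \leq Wr^2$, and in particular $A \leq WL^2$. Simon's
diameter bound holds in the form $L \leq \frac{2}{\pi}\sqrt{AW}$, see \cite{T}.
Thus for each $y \in \Sigma$
$$
\int_\Sigma \log \frac{L}{|f-f(y)|}\,d\mu_g
\leq \int_0^L \min(A,Wr^2)\,\frac{dr}{r}
\leq A\Big(\frac{1}{2} + \log \frac{2W}{\pi}\Big) \leq \frac{7}{2}\,A.
$$
Let $\varphi$ be a first eigenfunction with $\|\varphi\|_{L^2} = 1$, and let
$\nu = \varphi\,\mu_g$. As $\nu(\Sigma) = 0$, we can compute $I_f(\nu)$ with the
nonnegative kernel $\frac{1}{2\pi}\log (L/|f(x)-f(y)|)$. Theorem \ref{main}
and Schur's test give
$$
\frac{2-d}{\lambda_1} = (2-d)\,I_\Sigma(\nu) \leq I_f(\nu) \leq \frac{7A}{4\pi},
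$$
which is the claim.
\end{proof}

\section{The energy of surfaces with a short period}

\subsection{A lower bound in arbitrary genus}

For $p \geq 1$ we consider the conformal invariant
$$
m(\Sigma) = \min \Big\{ \int_\Sigma |\theta|^2: \theta
\mbox{ is a smooth closed one-form},\,
[\theta] \in H^1(\Sigma,\Z) \backslash \{0\} \Big\}.
$$
This is the squared length of a shortest period of the Jacobian, as studied
in \cite{B-S}. The proof of the next theorem adapts a principle from
\cite{S-U,B-N}: a map into the circle with small mean oscillation is
contracted to a point by its averages. We replace the averages by the
extension from Corollary \ref{extension}.

\begin{thm}\label{period}
Let $\Sigma$ be a closed Riemann surface of genus $p \geq 1$. Then any
branched conformal immersion $f:\Sigma \to \R^n$ satisfies
$$
\W(f) \geq 8\pi - 12\pi^2 (\log 2)\, m(\Sigma).
$$
\end{thm}

\begin{proof}
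The number $m(\Sigma)$ is continuous under uniform convergence of metrics.
By Lemma \ref{approx} we may therefore assume that $f$ is a smooth embedding,
and also that $d < 2$. Let $\theta$ realize $m(\Sigma)$, and define
$$
\varphi = (\varphi_1,\varphi_2) = \exp\Big(2\pi i \int \theta\Big):
\Sigma \to S^1 \subset \R^2.
$$
Corollary \ref{extension} provides constants $c_j$ and measures $\nu_j$ with
bounded density, such that $U_j = c_j + U_{f_\ast \nu_j}$ satisfies
$U_j \circ f = \varphi_j$ and
\begin{equation}\label{first}
\sum_{j=1}^2 I_f(\nu_j) \leq \frac{4\pi^2\, m(\Sigma)}{2-d}.
\end{equation}
We regard $\R^n$ as a subspace of $\R^n \times \C$, and consider
$U = (U_1,U_2)$ on this larger space. It is continuous, and invariant under
rotations of the factor $\C$.

Choose a loop $\gamma$ in $\Sigma$ with $\int_\gamma \theta \neq 0$, and a point
$Z \in f(\Sigma)$. For $t \in [0,1]$, the formula
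$$
(s,t) \mapsto U\Big((1-t)f(\gamma(s)) + tZ,\,
\sqrt{t(1-t)}\,|f(\gamma(s))-Z|\Big)
$$
gives a homotopy in $\R^2$ from $\varphi \circ \gamma$ to a constant of length
one. Since $\varphi \circ \gamma$ has nonzero winding number, the homotopy has a
zero. As $|U| = 1$ on $f(\Sigma)$, this zero occurs for some $t \in (0,1)$ and
$X = f(\gamma(s)) \neq Z$. Hence $U$ vanishes on the circle
$$
S = \{q\} \times \{|\zeta| = r\}, \quad \mbox{ where }
q = (1-t)X+tZ, \quad r = \sqrt{t(1-t)}\,|X-Z| > 0.
$$
Each point of $S$ has the same squared distance from $f(x)$, namely
$$
w(x) = |f(x)-q|^2 + r^2 = (1-t)\,|f(x)-X|^2 + t\,|f(x)-Z|^2.
$$
We introduce the kernel
$$
K(x,y) = \log \frac{\sqrt{w(x)\,w(y)}}{r\,|f(x)-f(y)|}.
$$
It is nonnegative, since
$r|f(x)-f(y)| \leq r|f(x)-q| + r|f(y)-q| \leq \sqrt{w(x)\,w(y)}$.
To bound it from above, define a continuous function
$\alpha:\Sigma \to [0,\frac{\pi}{2}]$ by
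$$
\sin \alpha = \frac{\sqrt{1-t}\,|f-X|}{\sqrt{w}}, \quad
\cos \alpha = \frac{\sqrt{t}\,|f-Z|}{\sqrt{w}}.
$$
Ptolemy's inequality states that
$$
|X-Z|\,|f(x)-f(y)| \geq
\Big|\,|f(x)-X|\,|f(y)-Z| - |f(y)-X|\,|f(x)-Z|\,\Big|.
$$
Multiplying by $\sqrt{t(1-t)}$, we obtain
$$
K(x,y) \leq \log \frac{1}{|\sin(\alpha(x)-\alpha(y))|}
= \log \frac{2}{|e^{2i\alpha(x)} - e^{2i\alpha(y)}|}.
$$
Now $X,Z \in f(\Sigma)$ and $\Sigma$ is connected, so $e^{2i\alpha}$ maps $\Sigma$
onto a half circle. The logarithmic capacity of the half circle is
$\sin \frac{\pi}{4}$, see Chapter 5 of \cite{Ra}. Lifting its equilibrium measure
by a Borel section, we get a probability measure $\lambda$ on $\Sigma$ with
\begin{equation}\label{second}
\iint K\,d\lambda\,d\lambda \leq \log (2\sqrt{2}) = \frac{3}{2}\log 2.
\end{equation}
In particular $f_\ast \lambda$ has finite energy.

Let $\sigma$ be the uniform probability measure on $S$. We define measures of
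total mass zero on $\R^n \times \C$ by
$$
\sigma_j = f_\ast(\varphi_j \lambda) -
\Big(\int_\Sigma \varphi_j\,d\lambda\Big)\,\sigma
\quad \mbox{ for } j = 1,2.
$$
Using $\iint \log|y-y'|\,d\sigma\,d\sigma = \log r$ and the formula for $w$,
we compute
$$
I(\sigma_j) = \frac{1}{2\pi}
\iint K(x,y)\,\varphi_j(x)\,\varphi_j(y)\,d\lambda(x)\,d\lambda(y).
$$
Since $K \geq 0$ and $|\varphi| = 1$, we infer from \eqref{second} that
$\sum_j I(\sigma_j) \leq \frac{3}{4\pi}\log 2$. Finally, $U = 0$ on $S$ and
$U \circ f = \varphi$. Together with Cauchy-Schwarz and \eqref{first}, this yields
$$
1 = \int_\Sigma |\varphi|^2\,d\lambda = \sum_{j=1}^2 \int U_j\,d\sigma_j
= \sum_{j=1}^2 I(f_\ast \nu_j,\sigma_j)
\leq \Big(\frac{4\pi^2\, m(\Sigma)}{2-d} \cdot \frac{3\log 2}{4\pi}\Big)^{\frac{1}{2}}.
$$
Thus $2-d \leq 3\pi (\log 2)\,m(\Sigma)$, and the theorem follows on
multiplying by $4\pi$.
\end{proof}

\subsection{Degenerating surfaces}

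\begin{cor}\label{degenerate}
Let $f:\Sigma \to \R^n$ be a branched conformal immersion.
\begin{itemize}
\item[{\rm (a)}] If $\Sigma = \C/(\Z \oplus \Z(a+ib))$ with $b > 0$, then
$\W(f) \geq 8\pi - 83/b$.
\item[{\rm (b)}] If $p \geq 2$ and the hyperbolic metric has a nonseparating,
simple closed geodesic of length $\ell$, then
$$
\W(f) \geq 8\pi - \frac{42\,\ell}{{\rm arccot}\,(\sinh \frac{\ell}{2})}.
$$
\end{itemize}
\end{cor}

\begin{proof}
We have $12\pi^2 \log 2 < 83$. In case (a) the form $\theta = dy/b$ shows that
$m(\Sigma) \leq 1/b$. In case (b), the collar about the geodesic is conformal to
$\R/\Z \times (-h,h)$ with $h = \frac{1}{\ell}\,{\rm arccot}(\sinh \frac{\ell}{2})$,
see Section 5.3 of \cite{K-L}. Let $\theta = \chi'(t)\,dt$ on the collar and
$\theta = 0$ elsewhere, where $\chi$ increases from $0$ to $1$ and is constant near
$\pm h$. This form has integer periods, and it is not exact because the geodesic
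does not separate. Letting $\chi$ approach a linear function, we get
$m(\Sigma) \leq \frac{1}{2h}$.
\end{proof}

For fixed $p$ and $n$, the limits $b \to \infty$ and $\ell \to 0$ recover the
lower bound $8\pi$ from Section 5 of \cite{K-L}. What is added here is that the
estimate is explicit and holds for all $p$ and $n$ at once. The rate in
Theorem \ref{period} is not claimed to be optimal.

Since $8\pi - 83/16 > 2\pi^2$, we obtain $\W(f) > 2\pi^2$ in every genus and
codimension whenever $m(\Sigma) \leq \frac{1}{16}$. Theorem \ref{period} says nothing
about the pinching of a separating curve, along which the Jacobian need not
degenerate. This is the case where $\omega^n_p$ enters in \cite{K-L}. The inequality
$\omega^n_p > 8\pi$ would follow from $\beta^n_q > 6\pi$ for all $q \geq 1$, which we
have not been able to prove.

{\small\begin{thebibliography}{K-L-S}

\bibitem[A]{A} L. Ahlfors: Conformal invariants: topics in geometric function
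theory, McGraw-Hill, New York (1973).

\bibitem[B-N]{B-N} H. Brezis and L. Nirenberg: Degree theory and BMO, Part I:
compact manifolds without boundaries, {\em Selecta Math.} {\bf 1} (1995), 197--263.

\bibitem[B-S]{B-S} P. Buser and P. Sarnak: On the period matrix of a Riemann
surface of large genus, {\em Invent. Math.} {\bf 117} (1994), 27--56.

\bibitem[C-L-Y]{C-L-Y} S.Y. Cheng, P. Li and S.T. Yau: Heat equations on minimal
submanifolds and their applications, {\em Amer. J. Math.} {\bf 106} (1984),
1033--1065.

\bibitem[G]{G} H. Grunsky: Koeffizientenbedingungen f\"ur schlicht abbildende
meromorphe Funktionen, {\em Math. Z.} {\bf 45} (1939), 29--61.

\bibitem[H-H]{H-H} L. Heller and S. Heller: Free and constrained Willmore
minimizers of high genus in the 3-sphere, arXiv:2612.20883 (2026).

\bibitem[K-P-S]{K-P-S} D. Khavinson, M. Putinar and H. Shapiro: Poincar\'e's
variational problem in potential theory, {\em Arch. Ration. Mech. Anal.}
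{\bf 185} (2007), 143--184.

\bibitem[Kr]{Kr} M.G. Krein: Compact linear operators on functional spaces with
two norms (translation of the 1947 original), {\em Integral Equations Operator
Theory} {\bf 30} (1998), 140--162.

\bibitem[Ku]{Ku} R. K\"uhnau: Verzerrungss\"atze und Koeffizientenbedingungen vom
Grunskyschen Typ f\"ur quasikonforme Abbildungen, {\em Math. Nachr.} {\bf 48}
(1971), 77--105.

\bibitem[K-L]{K-L} E. Kuwert and Y. Li: $W^{2,2}$-conformal immersions of a closed
Riemann surface into $\R^n$, {\em Comm. Anal. Geom.} {\bf 20} (2012), 313--340.

\bibitem[K-L-S]{K-L-S} E. Kuwert, Y. Li and R. Sch\"atzle: The large genus limit
of the infimum of the Willmore energy, {\em Amer. J. Math.} {\bf 132} (2010),
37--51.

\bibitem[K-S]{K-S} E. Kuwert and R. Sch\"atzle: Closed surfaces with bounds on
their Willmore energy, {\em Ann. Sc. Norm. Super. Pisa Cl. Sci.} {\bf 11} (2012),
605--634.

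\bibitem[La]{La} N.S. Landkof: Foundations of modern potential theory,
Springer Verlag, Berlin (1972).

\bibitem[Lax]{Lax} P. Lax: Symmetrizable linear transformations,
{\em Comm. Pure Appl. Math.} {\bf 7} (1954), 633--647.

\bibitem[LY]{LY} P. Li and S.T. Yau: A new conformal invariant and its
applications to the Willmore conjecture and the first eigenvalue of compact
surfaces, {\em Invent. Math.} {\bf 69} (1982), 269--291.

\bibitem[M-N]{M-N} F.C. Marques and A. Neves: Min-max theory and the Willmore
conjecture, {\em Ann. of Math.} {\bf 179} (2014), 683--782.

\bibitem[Me]{Me} U. Menne: Weakly differentiable functions on varifolds,
{\em Indiana Univ. Math. J.} {\bf 65} (2016), 977--1088.

\bibitem[N-W]{N-W} R. Ni and P. Wang: The Willmore conjecture for $2$-tori in the
$n$-sphere, arXiv:2612.14351 (2026).

\bibitem[Ra]{Ra} T. Ransford: Potential theory in the complex plane,
Cambridge University Press, Cambridge (1995).

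\bibitem[R]{R} T. Rivi\`ere: Lipschitz conformal immersions from degenerating
Riemann surfaces with $L^2$-bounded second fundamental forms,
{\em Adv. Calc. Var.} {\bf 6} (2013), 1--31.

\bibitem[S-U]{S-U} R. Schoen and K. Uhlenbeck: Boundary regularity and the
Dirichlet problem for harmonic maps, {\em J. Differential Geom.} {\bf 18} (1983),
253--268.

\bibitem[S]{S} L. Simon: Existence of surfaces minimizing the Willmore
functional, {\em Comm. Anal. Geom.} {\bf 1} (1993), 281--326.

\bibitem[T]{T} P. Topping: Mean curvature flow and geometric inequalities,
{\em J. Reine Angew. Math.} {\bf 503} (1998), 47--61.

\end{thebibliography}}
\end{document}
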